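\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\PP{\mathbf P}\def\CC{\mathbb C}\def\SS{\mathbb S}\def\OO{\mathcal O}
\def\E{\mathcal E}\def\G{\mathcal G}\def\cH{\mathcal H}\def\K{\mathcal K}
\def\cR{\mathcal R}\def\cM{\mathcal M}
\def\rr{\overline{\mathcal R}}\def\mm{\overline{\mathcal M}}
\def\dr{\delta_0^{\rm ram}}\def\Dr{\Delta_0^{\rm ram}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{The rational connectedness of the Prym moduli space of genus $10$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A connected \'etale double cover of a smooth complex curve $C$ of genus $g$ is determined by a line bundle $\eta$ of order two. The moduli space $\cR_g$ of pairs $[C,\eta]$ has a compactification $\pi\colon\rr_g\to\mm_g$ by stable Prym curves, see \cite{FL}. It is unirational for $g\leq7$ and uniruled for $g=8,9$, see \cite{FV1}, \cite{FV3}, \cite{FV4} and the references there. At the other end, $\rr_g$ is of general type for $g\geq13$ by \cite{FL}, \cite{Br}, \cite{FJP}, \cite{F}, and $\kappa(\rr_{12})\geq0$ by \cite{FL}, \cite{CEFS}. In \cite{FV4} the genera $10$ and $11$ are singled out as those for which not even a conjecture is available.

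In this paper we settle the first of these cases.

\begin{theorem}\label{main}
The Prym moduli space $\rr_{10}$ is rationally connected.
\end{theorem}

In particular $\kappa(\rr_{10})=-\infty$, and a smooth projective model of $\cR_{10}$ has no holomorphic forms of positive degree and satisfies $CH_0=\mathbb Z$. The proof starts on the ramification divisor $\Dr$ of $\pi$. Its general point is a curve $C$ of genus $9$ with two points $x,y$ and a square root $\eta$ of $\OO_C(x+y)$.

\begin{theorem}\label{boundary}
The divisor $\Dr\subset\rr_{10}$ is covered by unirational threefolds. There is a curve class $\gamma$, non-negative on all effective divisors of $\rr_{10}$, such that $K_{\rr_{10}}\cdot\gamma\leq-1$.
\end{theorem}

The threefolds come from a hidden symmetry. By Mukai \cite{M2}, the pointed curve $(C,x,y)$ is cut out on the Lagrangian Grassmannian $LG(3,6)$ by a five-dimensional space $V$ of pairs $(A,B)$ of symmetric $3\times3$ matrices. We show that $\eta$ is encoded by a linear map $\phi\colon V\to\mathfrak{sl}_3$, a quadratic form $q$ on $V$ and a constant $c$, subject to a quartic identity. When $c\neq0$, the identity reads
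$$\tr(m^4)-\tfrac14\tr(m^2)^2=c\,q^2,\qquad m=\begin{pmatrix}\phi&B\\ cA&\phi^t\end{pmatrix}.$$
It is invariant under $SO_6$, whereas the curve is preserved only by the subgroup $GL_3$.

To deduce Theorem \ref{main} we consider a general fibre $F$ of the maximal rationally connected fibration. We show that $F$ meets $\Dr$, hence has dimension at least four. This forces $F$ to contain a curve with three unramified nodes, and therefore a pencil coming from a Nikulin surface of genus $7$. No movable divisor can be disjoint from such a fibre.

Several ingredients are due to others. The rank two bundles of Section 2, and their relation to the dual quartic, were found by Iliev and Ranestad \cite{IR}; see \cite{Ku} for the derived categories. Proving uniruledness by sweeping a boundary divisor is the method of \cite{FV3}. Mukai varieties and degenerations with many exceptional components were applied to spin curves in \cite{FV2}.

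The paper is organized as follows. Section 1 collects facts about $\rr_{10}$ and its boundary. In Section 2 we describe the Iliev--Ranestad bundles explicitly, and in Section 3 we establish the quartic identity. Theorem \ref{boundary} is proved in Section 4 and Theorem \ref{main} in Section 5.

\section{Families of stable Prym curves}

We follow the notation of \cite{FL}. Thus $\pi^*\delta_0=\delta_0'+\delta_0''+2\dr$. On $\Delta_i$ the Prym bundle is non-trivial only on the side of genus $i$, and on $\Delta_{i:10-i}$ it is non-trivial on both sides. A node is \emph{ramified} if it is replaced by an exceptional component. The classes $\lambda$ and the boundary classes span $\mathrm{Pic}(\rr_{10})_{\mathbb Q}$, see \cite{Pu}. If $\mathbf R$ is the smooth stack of stable Prym curves of genus $10$, then
$$K_{\mathbf R}=13\lambda-2\textstyle\sum_i\pi^*\delta_i+\dr,\qquad K:=K_{\rr_{10}}=K_{\mathbf R}-\delta_1-\delta_9-\delta_{1:9}.$$
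Degrees and vanishing orders on curves are computed after stable reduction, so they are rational numbers. A curve class is \emph{movable} if it is non-negative on all effective divisors.

\subsection{Pencils.}\label{pencils}
Attaching a pencil of plane cubics to a fixed curve gives covering curves $R_9$, $R_1$, $R_{1:9}$ of $\Delta_9$, $\Delta_1$, $\Delta_{1:9}$. We scale them so that $\lambda=1$. Each has $\pi^*\delta_0=12$ and degree $-1$ on the divisor it covers. One has $\dr=0$ and $K=-8$ on $R_9$, while $\dr=4$ and $K=-4$ on the other two.

A general pencil of genus $h$ curves on a $K3$ surface has $\lambda=h+1$ and $\delta_0=6h+18$. For $h\leq7$ and $h\neq6$, a general Prym curve of genus $h$ moves in such a pencil on a Nikulin surface, and then $\dr=8$ and $\delta_0''=0$ \cite[Theorem 0.2, Proposition 1.4]{FV1}. In both cases $h-1$ general base points can be prescribed, and each has $\psi=1$.

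\subsection{Discrepancies.}
By \cite[Theorem 6.7]{FL}, a point of $\rr_{10}$ is a non-canonical singularity only if the curve has an elliptic tail with $j=0$ on which $\eta$ is trivial. We need a quantitative version.

\begin{lemma}\label{discr}
If $u\colon W\to\rr_{10}$ is a generically finite holomorphic map from a manifold of dimension $27$, then $K_{W/\rr_{10}}+8u^*\delta_9$ is effective.
\end{lemma}
\begin{proof}
Near a general point of a divisor of $W$, a cyclic cover of $W$ maps to a chart $\CC^{27}$ of $\mathbf R$, equivariantly for an automorphism $\sigma$. If $\mathrm{Fix}(\sigma)$ contains canonical points, translate the map by a general one. This preserves the Jacobian and does not increase the orders of the boundary divisors, so the claim follows.

Otherwise a tail $E$ as above persists along $\mathrm{Fix}(\sigma)$. Let $\nu_i\geq0$ be the orders of a system of eigencoordinates. They are congruent modulo $1$ to the weights of $\sigma$. The Jacobian vanishes to order at least $\sum\nu_i-1$. If $\nu_0>0$ is the order of the parameter of the node $p\in E$, it suffices to prove that $\sum\nu_i+9\nu_0\geq1$.

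If $\sigma$ moves $E$, then the node parameters and the moduli of the permuted tails each contribute at least $\frac12$. Suppose $\sigma$ fixes $E$. Let $D$ be the normalization of the adjacent component, with its $n$ special points. Let $\rho_E,\rho_D$ be the weights on the tangent lines at $p$. Then $\nu_0\equiv\rho_E+\rho_D$, and the modulus of $E$ has weight $\{2\rho_E\}\in\{\frac13,\frac23\}$.

If $2g(D)-2+n\geq3$, some quadratic differential with simple poles at the other special points is regular and non-zero at $p$, so $\{2\rho_D\}$ is a further weight. Then either $\{2\rho_E\}+\{2\rho_D\}\geq1$ and we are done, or $\nu_0\geq\frac16$. If $2g(D)-2+n\leq2$, then $12\rho_D\in\mathbb Z$ and $\nu_0\geq\frac1{12}$. In both cases $\frac13+10\nu_0>1$.
\end{proof}

\subsection{The ramification divisor.}
Let $\mathbf Y\to\mathbf R$ be the smooth stack of stable Prym curves with a distinguished ramified node, whose branches $x,y$ are ordered. Let $Y$ be its coarse space. A general point is $(C,x,y,\eta)$, with $\eta^2=\OO_C(x+y)$. For fixed $C$ these data form an irreducible surface, namely the pull-back to $C\times C$ of multiplication by $2$ on the Jacobian. The smoothing parameter of the node is a square on $\mathbf R$, and the normal bundle of $\mathbf Y$ is $\mathcal N=\eta_x\otimes\eta_y$, with $\mathcal N^2=T_x\otimes T_y$.

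On $\mathbf Y$ we use the following classes: $\psi=\psi_x+\psi_y$; the pull-back $\delta$ of the total boundary of $\mm_9$; the divisor $\delta_{xy}$ where $x$ and $y$ collide; and the sum $\varrho$ of the other branches of $\Dr$. Then
\begin{equation}\label{restr}
\dr|_{\mathbf Y}=\varrho-\tfrac12\psi,\qquad K_{\mathbf R}|_{\mathbf Y}=13\lambda-2\delta-2\delta_{xy}+\varrho+\tfrac32\psi.
\end{equation}

\begin{proposition}\label{eff}
On $\mathbf Y$ the class $\Theta:=13\lambda-2\delta+\frac74\varrho+\frac78\psi$ is effective, and the class $5\psi-18\delta_{xy}$ is pseudo-effective.
\end{proposition}
\begin{proof}
Let $M_C$ be the kernel of $H^0(K_C)\otimes\OO_C\to K_C$. By \cite{FMP}, the theta divisor of $\wedge^4M_C^\vee$ is $C_4-C_4$. If $\eta(-x)\in C_4-C_4$, then $C$ carries a function with at most $10$ distinct zeros and poles, among them $x$ and $y$. Such curves depend on at most $2\cdot9-3+10=25$ moduli. Hence $H^0(\wedge^4M_C^\vee\otimes\eta(-x))=0$ at a general point of $\mathbf Y$.

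We extend this bundle in codimension one. Let $\omega$ be the pull-back to the universal curve of the dualizing sheaf of the unpointed stable model. After a local base change, insert an exceptional curve at every separating node of that model, and call their sum $E_s$. Extend $M_C$ as the kernel of the surjection from the Hodge bundle onto $\omega(-E_s)$. Twist $\eta(-x)$ by the exceptional curves over the ramified separating nodes. The resulting bundle has rank $70$, and modulo the base $c_1/70=\frac12(\omega+y-x-E')$, where $E'$ is the sum of the remaining exceptional curves.

Write $\delta_s$ and $\delta_{E'}$ for the parts of $\delta$ corresponding to $E_s$ and $E'$, and set $\kappa=12\lambda-\delta$. By Grothendieck--Riemann--Roch, the theta divisor has $70$ times the class
$$\frac{16}7\cdot\frac{9(\kappa-\delta_s)-32\lambda}{128}+\frac{\kappa+\psi+\delta_{E'}}8-\lambda
=\frac17\Bigl(13\lambda-2\delta+\frac78\psi+\frac78\delta_{E'}-\frac98\delta_s\Bigr).$$
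Since $\delta_{E'}\leq2\varrho+\delta_s$, the first claim follows. For the second, apply the Hodge index theorem to $x+y+2E_0-\omega/8$ on a one-parameter family, where $E_0$ is the sum of the rational tails carrying $x$ and $y$.
\end{proof}

\section{Vector bundles on the Mukai variety of genus $9$}

Let $\SS$ be the space of symmetric $3\times3$ matrices, and write $X^\#$ for the adjugate of $X$. The Lagrangian Grassmannian $\Sigma\subset\PP^{13}$ is the closure of the set of Lagrangians $\{(Xv,v)\}\subset\CC^3\oplus\CC^3$, with coordinates $(1,X,X^\#,\det X)$ for $X\in\SS$. We fix $x=(1,0,0,0)$ and $y=(0,0,0,1)$, whose common stabilizer in $Sp_6$ is $GL_3$. The linear forms vanishing at both points are
$$w=(A,B)\in\SS\oplus\SS,\qquad w(X)=\tr(AX)+\tr(BX^\#).$$
A general five-dimensional subspace $V\subset\SS\oplus\SS$ cuts out a canonical curve $C\ni x,y$. By \cite{M2}, the map $G(5,12)/GL_3\dashrightarrow\cM_{9,2}$ is birational.

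We recall from \cite[Section 2]{IR} that the singular hyperplane sections of $\Sigma$ form a quartic hypersurface. Its smooth locus is one orbit, consisting of sections $w$ with a single singular point $z_w$. Its singular locus is irreducible, arithmetically Cohen--Macaulay of codimension $4$ in $\PP^{13}$, and lies on no quadric. On $\SS\oplus\SS$ the quartic is
$$f(A,B)=2\tr(ABAB)-\tr(AB)^2.$$
From now on $V$ is very general. The threefold $Q=\{f=0\}\subset\PP(V)$ then has finitely many nodes, which lie on no quadric and are permuted transitively by monodromy. We write $Q^\circ$ for its smooth locus.

\subsection{The bundles.}
Take $w_0(X)=\tr X$, so that $z_{w_0}=y$. Its stabilizer is generated by $SO_3$ and by the traceless translations. Let $S$ be the spin representation, and write $\CC^3\otimes S=S\oplus S^3$. For traceless $X$, Clifford multiplication gives a surjection
$$(\CC^3\oplus\CC^3)\otimes S\longrightarrow S,\qquad(u,v)\otimes s\mapsto(u-Xv)\cdot s.$$
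It factors through a fixed quotient $U=S\oplus S^3$. Its Pl\"ucker coordinates span the same space as $1$ and the entries of $X$ and $X^\#$. So it extends to a morphism from $\{w_0=0\}\setminus\{y\}$ to $G(2,6)$, which is the projection from $y$. We obtain an equivariant rank two bundle $E$, generated by $U$, with $\det E=\OO(1)$. It comes with a map $\mathcal Q\otimes S\to E$, where $\mathcal Q$ is the tautological quotient bundle.

In the chart $(\det Z,Z^\#,Z,1)$, a section in $S\subset U$ has the zero scheme $\{Z^\#\in\CC vv^t\}$, with $v$ isotropic. This is generically reduced, and it is the union of a quadric threefold and a cone over the Veronese surface. Hence $c_2(E)$ has degree $6$.

By homogeneity we get bundles $E_w$. They form a twisted family $\E$, which exists \'etale locally in $w$ and is unique up to scalars. We write $\E_z$ for its restriction to $\{z\}\times Q^\circ$. The bundle $\cH:=\E_x\otimes\E_y$ is untwisted and carries the quadratic form $\det\colon\cH\to\OO$. For $g\in\mathfrak{sl}_3$ we set
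$$N_w(g):=\tr(gBg^tA)+2\tr(g^2BA)-\tfrac12\tr(g^2)\tr(AB).$$

\begin{proposition}\label{res}
There is a surjection $\mu\colon\mathfrak{sl}_3\otimes\OO\to\cH(1)$ with $\det\mu(g)=-N_w(g)$. It identifies $\cH(1)$ with the restriction to $Q^\circ$ of the cokernel of an injective map $\OO_{\PP(V)}(-2)^8\to\OO_{\PP(V)}^8$. In particular $H^0(Q^\circ,\cH(2))=\mathrm{Hom}(V,\mathfrak{sl}_3)$.
\end{proposition}
\begin{proof}
Contracting $S\otimes S$ gives a map $\mu\colon\mathfrak{gl}_3=\mathcal Q_x\otimes\mathcal Q_y\to(E_w)_x\otimes(E_w)_y$. To compute it, move a general triple $(w,x,y)$ to $(w_0,0,D)$, where $D=\mathrm{diag}(a_1,a_2,a_3)$ is traceless. The inverse move is $(u,v)\mapsto(u,v-D^{-1}u)$. It shows that $w=(I,-D^2/\det D)$ and that $g$ becomes $T=-gD$. Then $\mu(g)$ is the quaternion with real part $\tr T$ and imaginary coordinates $T_{ij}-T_{ji}$. Taking into account the trivialization of $\OO(1)$ at $y$, we find
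$$\det D\cdot\det\mu(g)=\Bigl(\sum a_ig_{ii}\Bigr)^2+\sum_{i<j}(a_jg_{ij}-a_ig_{ji})^2=N_{(I,D^2)}(g).$$
So $\det\mu=-N$, and $\mu$ has degree one in $w$.

For $A=I$ and $B$ diagonal, $N$ splits into four binary forms, each with discriminant a non-zero multiple of $f$. Hence $\det N$ is a non-zero multiple of $f^4$. Since $N$ has corank at least $4$ along $Q$, the matrix $fN^{-1}$ has quadratic entries. So $N$ is part of a matrix factorization of $f$, and has rank exactly $4$ on $Q^\circ$. Therefore $\mu$ is surjective and $\cH(1)=\mathrm{Im}(N|_{Q^\circ})=\mathrm{Coker}(fN^{-1})$. This cokernel has depth $3$, which gives the last claim.
\end{proof}

\subsection{Restriction to surfaces and curves.}
A very general hyperplane $W\subset V$ defines a $K3$ surface $X_W\supset C$ of Picard number one, and a smooth quartic surface $\widehat X=Q\cap\PP(W)$. The next statement is essentially contained in \cite{IR}.

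\begin{proposition}\label{fm}
The surface $\widehat X$ has Picard number one, and $\E$ induces an equivalence $\Phi$ from $D^b(X_W)$ to the twisted derived category of $\widehat X$. For every $w\in Q^\circ$ the bundle $E_w|_C$ is semistable, with $h^0\geq6$. If it is not stable, its factors lie in the finite set $W^2_8(C)$.
\end{proposition}
\begin{proof}
On $X_W$ the bundles are globally generated with $c_2\neq0$, hence stable. Their Mukai vector is $(2,H,4)$, so their moduli space is a $K3$ surface of Picard number one \cite{M1}. If the classifying map from $\widehat X$ were not dominant, then $\chi(\cH|_{\widehat X})$ would be $8$. But it is $0$ by Proposition \ref{res}. A dominant morphism of $K3$ surfaces is an isomorphism, and a twisted universal sheaf induces an equivalence \cite{Ca}.

The bound $h^0\geq6$ follows from Riemann--Roch on $X_W$ and semicontinuity. Since $z_w\notin\langle C\rangle$, the map $\wedge^2U\to H^0(K_C)$ is surjective. Its six-dimensional kernel contains the summand $\Sym^2S\subset S\otimes S^3$, so it is not of the form $\wedge^2U'$ with $\dim U'=4$. Thus every quotient line bundle of $E_w|_C$ has at least three sections, and therefore degree at least $8$.
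\end{proof}

\section{Ramified Prym curves and a quartic identity}

We fix a general square root $\eta$ of $\OO_C(x+y)$. We also write $\Phi$ for the functor $Rp_*(\E\otimes-)$ from $C$ to $Q^\circ$. Let $q$ be the determinant of the complex $\Phi(\eta(-x))$. It vanishes at $w$ exactly when $H^0(C,E_w\otimes\eta(-x))\neq0$.

\begin{lemma}\label{quadric}
The section $q$ is a quadratic form on $V$, and it vanishes at no node of $Q$. If $q(w)=0$, then $E_w|_C$ is stable. The map $w\mapsto E_w|_C$ has finite fibres.
\end{lemma}
\begin{proof}
A semistable rank two bundle with determinant $K_C$ has a theta divisor, which is a second order theta divisor on the Jacobian \cite{Ra}. Its translates by points of order two span the whole base point free system. Hence it contains no coset of the group of these points, and so it misses $\eta(-x)$ for general $(x,y,\eta)$. This shows that $q\neq0$, and proves the second claim.

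On $\widehat X$ the divisor of $q$ has square $16$, because $\Phi$ preserves the Euler form. So it lies in $|\OO(2)|$. As $H^1(\OO_{\widehat X}(k))=0$ for all $k$, the Enriques--Severi--Zariski argument shows that the same holds on $Q^\circ$. If $q$ vanished at a node for general $(x,y,\eta)$, it would vanish at all nodes by monodromy, which is impossible. Finally, if $E_w|_C$ were constant along a curve, then for general $(x,y,\eta)$ the quadric $q$ would have no zero on the closure of that curve.
\end{proof}

\subsection{A curve of degree $15$ in $\PP^6$.}

\begin{lemma}\label{base}
The bundle $L=K_C\otimes\eta^{-1}$ embeds $C$ in $\PP^6$, where it lies on exactly six independent quadrics. Their base scheme $\mathsf B$ is supported on the union of $C$ and a finite set. One has $\dim T_z\mathsf B\leq2$ for all $z\in C$, and $\dim T_z\mathsf B=1$ for general $z\in C$.
\end{lemma}
\begin{proof}
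Specialize to a rational curve with nine ramified nodes. Then $L=K_C\otimes\eta(-x-y)$ embeds the quasi-stable model as a rational normal sextic $R$ together with nine general secant lines $\ell_i$. By semicontinuity, including that of the degree of $\mathsf B$, it suffices to prove the assertions for this curve, the last one on each component.

View $\PP^6$ as the space of binary sextics. The quadrics through $R$ define the morphism
$$\varphi\colon\mathrm{Bl}_R\PP^6\to G(2,6)\subset\PP^{14},\qquad p\mapsto\partial_1p\wedge\partial_2p.$$
Its positive-dimensional fibres are the secant and tangent lines, and off $R$ they are reduced. It sends the secant $\langle a^6,b^6\rangle$ to $a^5\wedge b^5$, and these points form the Veronese surface $v_4(\PP^2)$. Put $o_i=\varphi(\ell_i)$ and $\Pi=\langle o_1,\dots,o_9\rangle\cong\PP^8$. Our quadrics correspond to the hyperplanes containing $\Pi$.

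No plane quartic is singular at six general points. So for $k\geq6$ the map $(l_1,\dots,l_k)\mapsto\sum l_i^4$ is a submersion whenever the points $[l_i]$ are general. Consequently:

\smallskip
\noindent$(*)$ A fixed subvariety of $\PP^{14}$ of dimension $d$ meets the set of linear combinations of $k\geq6$ of the $o_i$, with all coefficients non-zero, in dimension at most $d+k-15$.
\smallskip

A combination of $2\leq k\leq5$ of the $o_i$ is never decomposable. For $k\leq4$ this holds because any six of the vectors $a_i^5,b_i^5$ are independent. For $k=5$, the space of relations among these ten vectors would be isotropic. By Gale duality, five general secants of a twisted cubic would then have dependent Pl\"ucker vectors, which is false.

Thus $\Pi\cap\mathrm{Im}\,\varphi$ is finite, and $\Pi$ meets $v_4(\PP^2)$ and the image of the exceptional divisor only at the $o_i$. This proves the claims about the support of $\mathsf B$ and about the points of $R$.

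Finally, the images of $d\varphi$ along $\ell_1\setminus R$ sweep out a cone with vertex $o_1$, of dimension at most $6$, inside the tangent space of $G(2,6)$ at $o_1$. We claim that it misses $\langle o_2,\dots,o_9\rangle$. For combinations of at least six terms this is $(*)$. For at most five terms, project from $\langle a_1^5,b_1^5\rangle$ and use again that five general secants of a twisted cubic are independent. So $T_z\mathsf B=T_z\ell_1$ on $\ell_1\setminus R$.
\end{proof}

\begin{proposition}\label{finite}
The set $T=\{w\in Q^\circ:H^0(C,E_w\otimes\eta^{-1})\neq0\}$ is finite, and $h^0(C,E_w\otimes\eta^{-1})=1$ for $w\in T$.
\end{proposition}
\begin{proof}
The quadric $q$ vanishes on $T$. By Lemma \ref{quadric} it suffices to show that there are finitely many pairs $(E,[s])$, where $E$ is stable, $\det E=K_C$, $h^0(E)\geq6$ and $0\neq s\colon\eta\to E$.

If $s$ vanishes on a divisor $D$ of degree $d$, we have an extension
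$$0\to\eta(D)\to E\to L(-D)\to0.$$
With $j=h^0(\eta(D))$ we get $d\leq6$ and $d\leq2j+1$. Since $C$ has no $\mathfrak g^1_5$ and no $\mathfrak g^2_7$, the case $j>0$ leads to a trisecant line or a five-secant plane. Either would put an extra curve into $\mathsf B$. So $j=0$ and $d\leq1$.

If $d=0$, the extension class is a tensor of rank one in $H^0(L^2)^\vee\subset\Sym^2H^0(L)^\vee$, that is, a point of $\mathsf B$. By stability it does not lie on $C$. If $D=z$, the class annihilates the image of $\Sym^2H^0(L(-z))\to H^0(L^2(-2z))$. This map has corank $\dim T_z\mathsf B-1$. In both cases Lemma \ref{base} leaves finitely many possibilities.
\end{proof}

\subsection{Prym solutions.}
A basis $w_1,\dots,w_5$ of $V$ gives an isomorphism
$$\OO_C(1)\to K_C,\qquad\ell\mapsto\omega_\ell=\mathrm{Res}\,\frac{\ell\,dX}{w_1\cdots w_5}.$$
Let $v_x\in T_xC$ and $v_y\in T_yC$ be dual to $\omega_1(x)$ and $\omega_{\det X}(y)$. Trivialize $\eta_x$ and $\eta_y$ by square roots of these vectors. Their product $n\in\mathcal N$ satisfies $n^2=v_x\otimes v_y$.

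Off $T$, evaluation makes $\Phi(\eta)$ a rank two subbundle of $\E_x\oplus\E_y$. It is Lagrangian by the residue theorem. Its Pl\"ucker coordinates are $q$, $-q$ and a section of $\cH(2)$. After rescaling this section by a fixed constant, Proposition \ref{res} turns it into a linear map $\phi\colon V\to\mathfrak{sl}_3$. The Pl\"ucker relation becomes
\begin{equation}\label{identity}
4N_w(\phi(w))+c\,f(w)=q(w)^2\qquad\text{for all }w\in V,
\end{equation}
for some constant $c$. Let $\mathcal S$ be the affine scheme of all solutions $(A,\phi,B,q,c)$ of \eqref{identity}, where $A,\phi,B$ are now linear maps on $\CC^5$. The solutions just constructed, and their rescalings $(t\phi,tq,t^2c)$, are called \emph{Prym solutions}.

\begin{theorem}\label{component}
The Prym solutions are dense in a union of irreducible components of $\mathcal S$. A Prym solution determines $\eta$ and $n$.
\end{theorem}
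\begin{proof}
The solution determines $\Phi(\eta)|_{\widehat X}$, hence $\eta$. Replacing $n$ by $-n$ changes the sign of $\phi/q$. Prym solutions exist over all very general $(A,B)$. So it remains to show that, for fixed $(A,B)$, the only first order deformation of a Prym solution is rescaling.

Put $\G=\Phi(\eta^{-1})[1]$, which is the derived dual of $\Phi(\eta)$. A deformation of the solution deforms the Lagrangian subbundle, so it gives a section $\tau$ of $\Sym^2\G$ over $Q^\circ\setminus T$. We must show that $\tau=0$. By Proposition \ref{finite}, near a point of $T$ the complex $\G$ is $[\OO\to\OO^3]$, given by a regular sequence. Its derived symmetric square $[\OO^3\to\OO^6]$ is a sheaf of depth at least two. Hence $\tau$ extends to a morphism $\Phi(\eta)\to\G$ in the derived category of $Q^\circ$.

For $z\in C\setminus\{x\}$, the natural maps $\CC_z\to\eta[1]$ and $\eta^{-1}\to\CC_z$ give a composition
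$$\E_z\longrightarrow\Phi(\eta)[1]\stackrel{\tau}\longrightarrow\Phi(\eta^{-1})[2]\longrightarrow\E_z[2].$$
Let $\beta_z\in H^2(Q^\circ,\OO)$ be its trace. The first arrow factors through $\Phi(\eta(-x))[1]$, so it vanishes where $q\neq0$. The open set $\{q\neq0\}\subset Q$ contains all the nodes. By Mayer--Vietoris, $\beta_z$ comes from $H^2(Q,\OO_Q)=0$.

On $\widehat X$ we have $\tau=\Phi(\tau')$, where $\tau'$ lies in the middle term of the exact sequence
$$0\to H^1(C,\eta^{-2})\to\mathrm{Ext}^1_{X_W}(\eta,\eta^{-1})\to H^0(C,K_C\otimes\eta^{-2}).$$
The trace identifies $\mathrm{Ext}^2_{\widehat X}(\E_z,\E_z)=\mathrm{Ext}^2_{X_W}(\CC_z,\CC_z)$ with $\CC$. Under this identification $\beta_z|_{\widehat X}$ is the value at $z$ of the image of $\tau'$. So $\tau'\in H^1(C,\eta^{-2})$. Such a class induces the skew form $(s,s')\mapsto\langle\tau',s\wedge s'\rangle$ on $H^0(E_w\otimes\eta)$. Since $\tau$ is symmetric, it vanishes on $\widehat X$, and hence everywhere.
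\end{proof}

\section{Threefolds in the ramification divisor}

The additive group $\mathsf U\cong\CC^3$ of skew matrices $\alpha$ acts on $\mathcal S$, fixing $B$, $q$ and $c$, by
\begin{equation}\label{action}
A\mapsto A+\alpha\phi-\phi^t\alpha-c\,\alpha B\alpha,\qquad\phi\mapsto\phi-c\,B\alpha.
\end{equation}
Indeed, the matrix $m$ of the introduction satisfies $\tr(m^4)-\frac14\tr(m^2)^2=c(4N+cf)$, and \eqref{action} conjugates $m$ by $\left(\begin{smallmatrix}1&0\\c\alpha&1\end{smallmatrix}\right)$. So $4N+cf$ is invariant for $c\neq0$, and by continuity for all $c$.

We fix a component $\mathcal P$ as in Theorem \ref{component}. It is $\mathsf U$-invariant. It carries a dominant rational map to $Y$, together with the rational section $n$ of $\mathcal N$.

\begin{proposition}\label{immersion}
At a general point of $\mathcal P$, the orbit map $\mathsf U\dashrightarrow Y$ is an immersion.
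\end{proposition}
\begin{proof}
Suppose $\alpha\neq0$ is in the kernel of the differential, and let $e$ span $\ker\alpha$. The variation $\dot A=\alpha\phi-\phi^t\alpha$ satisfies $e^t\dot Ae=0$, and it is induced by some $a\in\mathfrak{gl}_3$. We may assume that $B(V)$ is the space $\SS_0$ of traceless matrices, so that $V$ is the graph of a general map $A\colon\SS_0\to\SS$. Then $a\in\CC\oplus\mathfrak{so}_3$, and $\dot A=a\cdot A$.

Consider the five equations
$$e^t(a\cdot A)(b)\,e=0,\qquad b\in\SS_0,$$
of bidegree $(1,2)$ in $([a],[e])\in\PP^3\times\PP^2$. They impose independent conditions on $A$, unless $a$ is not scalar and $e$ is an eigenvector of $a$. That locus has dimension three, and on it at least four conditions are independent. So for general $A$ there are $\binom52\cdot2^2=40$ solutions, and they form an irreducible cover of $G(5,12)$. In particular $a$ is determined by $\alpha$.

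If $\alpha\mapsto a$ is injective on the kernel, then the kernel is a line and it singles out one of the $40$ solutions. The pairs $(V,\eta)$ form an irreducible cover of $G(5,12)$ of degree $2^{18}$. It would dominate a cover of degree $40$, which is absurd.

So we may take $a=0$. Then $\alpha\phi(w)$ is skew, that is, $\phi(V)\subset\CC I+e\otimes\CC^3$. Exchanging $x$ and $y$ transposes $\phi$, so also $\phi(V)\subset\CC I+\CC^3\otimes e'$ for some $e'$. Hence $\phi$ has rank at most one. Then $\phi$ and $q$ vanish on a hyperplane section of $Q$, contradicting Proposition \ref{finite}.
\end{proof}

\begin{lemma}\label{poles}
Along the line $t\mapsto t\alpha$ in a general orbit, $v_x\otimes v_y$ is a regular section of the bundle $T_x\otimes T_y$ of $\mm_{9,2}$ for finite $t$. It has a pole of order at most $6$ at $t=\infty$.
\end{lemma}
\begin{proof}
The statement makes sense on $\mathbf A\times\PP^1$, where $\mathbf A$ is the affine space of all $(A,\phi,B,c,\alpha)$, not subject to \eqref{identity}. Since $\psi$ is nef, the negativity lemma on a resolution of $\mathbf A\times\PP^1\dashrightarrow\mm_{9,2}$ shows that it suffices to check regularity at the general points of divisors of $\mathbf A\times\PP^1$. We also use that if a family is smooth along a section, then a generator of the tangent line stays regular on the stable model.

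For finite $t$, the fibres are smooth at $x$ and $y$ outside codimension two, and $v_x,v_y$ generate the tangent lines there. Near $t=\infty$, write $\alpha$ as the cross product with $e$, put $A_1=\alpha\phi-\phi^t\alpha$, and substitute $\widehat X=X/t+c\,t\,ee^t$. The equations become
$$t^2\Bigl(\tr(B\widehat X^\#)+\tr\bigl((A_1+A/t)\widehat X\bigr)-c\,e^tAe\Bigr)=0.$$
The point $y$ is unchanged and $x=(1/t,\,c\,ee^t,\,0,\,0)$. For general data, the limit is a general linear section through the limits of $x$ and $y$, so it is smooth at these points.

The residue acquires the factor $t^6/t^{10}$. The section $\det X$ is $t^3$ times a generator of $\OO(1)$ at $y$, and the section $1$ is $t^{-1}$ times a generator at $x$. So $v_y$ and $v_x$ have poles of orders $1$ and $5$.
\end{proof}

Let $\Gamma\colon\PP^1\to Y$ be a general such line. These curves cover $Y$, and $\psi\cdot\Gamma\leq6$. Put $c_9=\delta_9\cdot\Gamma$ and $c_0=\delta_{xy}\cdot\Gamma$. Write $(\delta_1+\delta_{1:9})\cdot\Gamma=c_0+c'$, where $c'$ counts the elliptic tails not containing $x$ and $y$. We define
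$$\gamma:=\Gamma+c_9R_9+(\delta_1\cdot\Gamma)R_1+(\delta_{1:9}\cdot\Gamma)R_{1:9}.$$
Let $\gamma'$ be obtained by omitting the pencils, of total weight $c_0$, that account for $\delta_{xy}$. The remaining pencils cover the elliptic tail divisors of $Y$, and $\gamma'$ has degree zero on these divisors. So $\gamma'$ is a movable class on $Y$.

\begin{theorem}\label{gamma}
The class $\gamma$ is movable on $\rr_{10}$, and $K\cdot\gamma\leq-1-4c_0$.
\end{theorem}
\begin{proof}
By Proposition \ref{immersion} there is a $23$-dimensional germ $P\subset\mathcal P$ such that $\mathsf U\times P\to Y$ is \'etale along $\{0\}\times P$. Let the direction $\alpha$ vary in an affine plane. We get a generically finite map $\PP^1\times P'\to Y$, with $\dim P'=25$, whose Jacobian vanishes to order two along $t=0$. By Lemma \ref{poles}, the section $n$ defines a regular map $\OO_{\PP^1}(-3)\to\mathcal N$. The product $J$ of this map with the Jacobian has degree
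$$\deg J=-2+3-K_{\mathbf R}\cdot\Gamma.$$

Near any point of $\PP^1$, choose a chart of $\mathbf R$ in which the automorphisms act linearly and the boundary branches are coordinate hyperplanes. Add $\zeta n$ (at infinity, $\zeta n/t^3$) in the direction normal to $\mathbf Y$, where $\zeta$ is a new variable. This is equivariant for the local monodromy. So it defines a map from a $27$-dimensional manifold to $\rr_{10}$ with Jacobian $J$, and Lemma \ref{discr} applies. Summing over $\PP^1$ gives $\deg J+c_0+c'+9c_9\geq2$, that is,
\begin{equation}\label{neg}
K\cdot\Gamma-8c_9\leq-1.
\end{equation}
Hence $K\cdot\gamma\leq-1-4(c_0+c')$.

By construction $\gamma$ is non-negative on every prime divisor other than $\Dr$. The class $\Theta$ has degree $-9$ on $R_9$ and degree $-2$ on the other elliptic pencils in $Y$. So $\Theta\cdot\gamma'\geq0$ reads $\Theta\cdot\Gamma\geq9c_9+2c'$. By \eqref{restr},
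$$\bigl(K-8\delta_9+\tfrac34\dr\bigr)\cdot\Gamma=\bigl(\Theta+\tfrac14\psi\bigr)\cdot\Gamma-9c_9-c'-3c_0\geq-3c_0.$$
Together with \eqref{neg}, this gives $\dr\cdot\gamma\geq\dr\cdot\Gamma+4c_0\geq\frac43$.
\end{proof}

Theorem \ref{boundary} follows from Proposition \ref{immersion} and Theorem \ref{gamma}.

\section{The rational connectedness of $\rr_{10}$}

Let $Z$ be a smooth projective model of the base of the maximal rationally connected fibration of a resolution of $\rr_{10}$. We assume that $\dim Z>0$. By \cite{GHS} and \cite{BDPP}, the variety $Z$ is not uniruled and $K_Z$ is pseudo-effective. The fibres of the resolution are rationally chain connected \cite{HMc}, so the map $\rr_{10}\dashrightarrow Z$ is regular and proper near a very general fibre $F$.

Every rational curve meeting $F$ lies in $F$. Every boundary stratum meeting $F$ dominates $Z$. It therefore meets $F$ properly and in general points, and it is not unirational. In particular $F$ misses $\Delta_0''$ and $\Delta_1$, because $\cM_{h,n}$ is unirational for $7\leq h\leq9$ and $n\leq6$, see \cite{Lo}.

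\begin{proposition}\label{dimF}
The fibre $F$ meets $\Dr$, and $\dim F\geq4$.
\end{proposition}
\begin{proof}
The second claim follows from the first and Proposition \ref{immersion}. Suppose that $F$ misses $\Dr$. Then it misses $\Delta_{1:9}$, since the pencil $R_{1:9}$ meets $\Dr$. Let $\mathcal T\subset T_{\mathbf R}$ be the foliation by the fibres. It is contained in $T_{\mathbf R}(-\log D)$, where $D=\Dr+\Delta_1+\Delta_{1:9}$. As $K_Z$ is pseudo-effective,
$$c_1(\mathcal T)\cdot\gamma\geq-K\cdot\gamma\geq1+4c_0.$$
On $R_1$ and $R_{1:9}$, the bundle $T_{\mathbf R}(-\log D)$ is filtered by trivial bundles and one line bundle of degree $2$. So $c_1(\mathcal T)$ has degree at most $2$ on these pencils, and $c_1(\mathcal T)\cdot\gamma'\geq1$.

The restriction of $T_{\mathbf R}(-\log D)$ to $\mathbf Y$ maps to $T_{\mathbf Y}(-\log(\varrho+\delta_{xy}))$. Hence $\det\mathcal T|_{\mathbf Y}$ embeds in an exterior power of the latter. By \eqref{restr} and adjunction,
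$$K_{\mathbf Y}+\varrho+\delta_{xy}+\tfrac{11}{72}\psi=\Theta+\tfrac14\varrho+\tfrac1{18}(5\psi-18\delta_{xy}).$$
This class is pseudo-effective. It remains so after subtracting the elliptic tail divisors, along which $\Theta$ vanishes to order at least $2$.

Pass to a log resolution of $Y$, and add all exceptional divisors to the boundary. Add also a general divisor with small coefficient, $\mathbb Q$-linearly equivalent to a small ample perturbation of $\frac{11}{72}\psi$. We obtain a log smooth pair with pseudo-effective log canonical class. By \cite[Theorem 1.3]{CP}, all quotients of tensor powers of its orbifold cotangent bundle have non-negative degree on movable classes. In the limit this gives $c_1(\mathcal T)\cdot\gamma'\leq\frac{11}{72}\,\psi\cdot\Gamma\leq\frac{11}{12}$, a contradiction.
\end{proof}

\subsection{A movable divisor.}
Let $M$ be the closure of the preimage of a general very ample divisor on $Z$. It is disjoint from $F$. We write
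$$M\equiv u\lambda-v\,\pi^*\delta_0+r\,\dr-\cdots,$$
omitting a multiple of $\delta_0''$ and the classes of reducible curves. We put $v'=v-r/2$.

As $M$ contains no boundary divisor, moving the attaching points on a fixed curve shows that all its boundary coefficients are non-positive. (For the components of $\pi^*\Delta_0$, use curves in $C\times C$ that miss the diagonal.) So $v,v'\geq0$ and $u>0$.

Let $\K\equiv7\lambda-\pi^*\delta_0-5\pi^*\delta_1-\cdots$ be the pull-back of the $K3$ divisor of \cite{FP}. It is covered by the preimages of $K3$ pencils of genus $10$, on which $\dr/\pi^*\delta_0=2^{18}/(2^{20}-1)$. Intersecting these curves with $M$ gives
\begin{equation}\label{k3}
u\geq7.09\,v-\theta r,\qquad\text{for a constant }1.7<\theta<1.8.
\end{equation}

\begin{lemma}\label{numbers}
One has $v,r>0$ and $0\leq7v-u<\max(v/2,r)$. The only separating nodes of curves in $F$ are those of elliptic tails.
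\end{lemma}
\begin{proof}
Suppose $F$ meets a divisor of reducible curves whose smaller side has genus $2\leq h\leq5$. That divisor is covered by $K3$ or Nikulin pencils with one base point. They lie in $F$, have degree $-1$ on the divisor, and are $K$-negative.

By Lemma \ref{discr}, the class $K-8\delta_9$ is negative on a covering rational curve of $F$. Adding to that curve multiples of these pencils and of the elliptic pencils, we get a movable class $\beta$ with $M\cdot\beta=0$ and $K\cdot\beta<0$. It has degree zero on $\delta_0''$ and on all classes of reducible curves. On $\beta$ we therefore have
$$2\K+\dr<\lambda,\qquad(7v-u)\lambda=v\K+r\dr.$$
If $r\leq0$, these relations and \eqref{k3} force $u=v=r=0$. So $r>0$, whence $v>0$, and the inequalities follow.

Return to the side of genus $h$. Assume first that $\eta$ is trivial on it, or that $h\leq4$. Then this pointed side varies in a unirational space. For non-trivial $\eta$ this follows from the classical models $y^2=f_2f_4$, $q_1q_3=q_2^2$, and quadric sections of the four-nodal cubic surface. So $F$ contains a pencil of plane cubics with trivial $\eta$, attached at two base points that are non-separating unramified nodes. This gives $u=10v$.

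In the remaining case, $F$ contains a Nikulin pencil of genus $5$ with one base point. Through its nodal members with unramified node pass Nikulin pencils of genus $4$ with three base points. Subtracting the two classes gives $u=8v$. Both values contradict $u\leq7v$.
\end{proof}

\subsection{Curves with three nodes.}
We say that a stratum has type $(j,k)$ if its general curve consists of $j$ elliptic tails attached to an irreducible main component with $k$ unramified nodes. For $j+k\leq3$, if such a stratum meets $F$, then $\eta$ is non-trivial on the normalization of the main component. Otherwise the stratum would be unirational.

\begin{lemma}\label{eight}
For the types $(2,0)$ and $(1,1)$, the moduli space of the main component is uniruled.
\end{lemma}
\begin{proof}
We argue as in \cite{FV3}. The space parametrizes Prym curves of genus $8$ with $n=2$ or $n=3$ marked points, together with a gluing sign in the second case. Normalize $\mm_{8,n}$ in its function field. The irreducible divisor $\Delta_0'$ is covered by Nikulin pencils of genus $7$ with $n+2$ base points. These have degree $42$ on $\Delta_0'$, and canonical degree $104-116+8+n<0$. So the canonical class is not pseudo-effective, and \cite{BDPP} applies.
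\end{proof}

\begin{proposition}\label{three}
The fibre $F$ meets a stratum of type $(0,3)$.
\end{proposition}
\begin{proof}
An elliptic tail can be moved inside $F$ until it acquires an unramified node. So it suffices to reach a type with $j+k=3$. We show that if $F$ meets a stratum of type $(j,k)$ with $j+k\leq2$, then it meets one of type $(j,k+1)$ or $(j+1,k-1)$. Assume not.

Choose a curve $\Xi\subset F$ in the closure of the stratum, passing through a general point and having constant tails. For $j=0$ it exists by Proposition \ref{dimF}. For $j>0$ we may also require $\lambda\cdot\Xi>0$. For type $(1,0)$ this is because the main component varies in at least two parameters, and otherwise we use Lemma \ref{eight}.

We now write divisor classes for their degrees on $\Xi$. Let $\chi$ be the sum of the $\psi$-classes at the points where the tails are attached. Along $\Xi$, every new non-separating node of the normalized main component is ramified. Every new separating node separates the two branches $p_i,q_i$ of one of the $k$ given nodes. Applying the Hodge index theorem to the divisors $p_i-q_i$, we find $\delta_0'\leq0$.

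We claim that
\begin{equation}\label{slopes}
\pi^*\delta_0\leq7\lambda+\min(5\chi,\lambda/3).
\end{equation}
The spaces $\mm_8$, $\mm_9$ and $\mm_{10}$ carry effective divisors of slopes $\frac{22}3$, $\frac{36}5$ and $7$. Hence $\pi^*\delta_0\leq2\dr\leq\frac{22}3\lambda$. For type $(2,0)$, Logan's divisor $h^0(4p+4q)\geq2$ gives $\lambda\leq10\chi$, see \cite{Lo}, and \eqref{slopes} follows.

For the other types, the remaining inequality says that $\K\cdot\Xi\geq0$, so we must check that the stratum is not contained in $\K$. The restrictions of the $K3$ divisor to $\mm_{9,2}$ and $\mm_{9,1}$ are effective. They have degrees $0$ and $3$ on the covering $K3$ pencils of genus $9$, which have $72$ nodal members. So they do not contain the divisor of irreducible nodal curves, as required.

Let $-b$ be the coefficient in $M$ of an elliptic tail divisor that meets $F$. The pencils of \ref{pencils} give $b=12v-u$ or $b=12v-u-4r$. Hence $b\geq\max(0,5v'-\frac32r)$. Taking the smallest $b$ that occurs, \eqref{slopes} and \eqref{k3} give
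$$0=M\cdot\Xi\geq u\lambda-v'\pi^*\delta_0-\tfrac r2\delta_0'+b\chi\geq\bigl(u-7v'-\tfrac r{10}\bigr)\lambda-\tfrac r2\delta_0'\geq1.6\,r\lambda-\tfrac r2\delta_0'.$$
So $\lambda=\delta_0'=0$, and therefore $j=0$. The normalization is then constant, and the classes $p_i-q_i$ have height zero, so they are constant too. Thus $\Xi$ is a point, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
A stratum of type $(0,3)$ that meets $F$ is covered by Nikulin pencils of genus $7$ with six base points. So $F$ contains such a pencil. It has $\lambda=8$, $\pi^*\delta_0=54$ and $\dr=8$, whence
$$7v-u=\tfrac v4+r.$$
Lemma \ref{numbers} now gives $r<v/4$, whereas \eqref{k3} gives $0.8\,r>v/4$. This contradiction shows that $Z$ is a point.
\end{proof}

\end{document}
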